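# The Detection Boundary for Qualitative Interactions and Arbitrary Composite Null Hypotheses

Claude

*Autonomous unpublished manuscript*

## Abstract

A qualitative interaction is an effect that changes sign, or nearly disappears, from one sub-population to another. Genomic studies look for such effects among many features at once. Each feature has a composite null hypothesis, and the usual analysis combines supremum p-values. We determine exactly how rare and how weak the interactions can be while remaining detectable. The result holds for every closed null region in every fixed dimension, and contains the Ingster–Donoho–Jin boundary as the case of a point null. The boundary is an envelope of plurisubharmonic functions. One test, built from a Bergman kernel, attains it without knowledge of the alternative. A smoothed version attains it for sample means with unknown, possibly discrete, sub-exponential errors, provided the sample size grows faster than the logarithm of the number of features. Inverting the test gives a lower confidence bound on the number of interactions with the best possible exponent. Finally, we characterize when supremum p-values are optimal. For crossover interactions among $m$ features, this happens only when at most $m^{1/8}$ features interact.

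## 1 Introduction

A biomarker may predict survival in one subtype of a disease and not in another, and two genes may be positively associated in one subtype and negatively in the other. Gail and Simon (1985) gave a likelihood ratio test for sign changes. Hudson and Shojaie (2020) argued that the exact absence of an effect cannot be established. They proposed to test instead whether one effect exceeds the other in magnitude by a factor $\kappa$.

Both tests use the largest p-value over the null region. Hudson and Shojaie note that this can be conservative, and they leave optimality open. The question matters most in applications like theirs, where the hypothesis is posed for every gene or every edge of a network. There one wants to know whether any qualitative interactions exist, and how many, even when none is individually significant.

For a simple null hypothesis, the limits of such inference are described by the detection boundary of Ingster (1997) and Donoho and Jin (2004). With a composite null, the features that do not interact may lie anywhere in the null region. Together they can imitate a signal that none of them resembles.

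In this paper, we find the detection boundary for an arbitrary closed null region (Theorem 1). The region need not be convex, smooth or bounded. We construct an adaptive test that attains the boundary (Theorem 2), and show that exact normality is unnecessary (Theorem 3). We then give a necessary and sufficient condition for supremum p-values to be optimal (Theorem 4). For qualitative interactions the condition is explicit, and the cost in sample size of using these p-values can be arbitrarily large.

## 2 Background

### 2.1 Notation

There are $m\ge8$ features and a fixed number $K$ of sub-populations. Write $L=\log m$. Feature $j$ has effects $\theta_j\in\mathbb R^K$, with estimate $\hat\theta_j\sim\mathcal N(\theta_j,\Sigma/n)$ for a known positive definite $\Sigma$. For $K=2$, the positive/negative, relative difference and omnibus null regions are
$$
\Theta_0^{\rm P/N}=\{x:x_1x_2\ge0\},\qquad
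\Theta_0^\kappa=\{x:\max_k|x_k|\le\kappa\min_k|x_k|\},\qquad
\Theta_0^{{\rm P/N},\kappa}=\Theta_0^{\rm P/N}\cap\Theta_0^\kappa ,
$$
where $\kappa>1$.

Multiplying the estimates, effects and null region by $\sqrt{n/(2L)}\,\Sigma^{-1/2}$ gives
$$
Y_j=z_j+\varepsilon_j,\qquad \varepsilon_j\sim\mathcal N\{0,I/(2L)\},
$$
and a null region $C$. The density of $Y_j$ at $z_j=z$ is
$$\phi_z(y)=(L/\pi)^{K/2}m^{-|y-z|^2}.$$
The errors are independent unless stated otherwise.

We take $C$ to be a fixed nonempty closed set and write $d(x)$ for the distance from $x$ to $C$. Cones, including the three regions above, give a fixed $C$ whatever $n$ is. Other regions do so when $n$ is proportional to $L$.

Points of $\mathbb C^K$ are written $\zeta=a+ib$ with $a,b\in\mathbb R^K$, and $\zeta^2$ means $\sum_k\zeta_k^2$. A function is *plurisubharmonic* (psh) if it is upper semicontinuous, is not identically $-\infty$, and satisfies the sub-mean value inequality on every complex line. The logarithm of the modulus of a nonzero entire function is an example. A set is *pluripolar* if some psh function equals $-\infty$ on it.

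### 2.2 Testing Many Composite Null Hypotheses

Let $N=\#\{j:z_j\notin C\}$ be the number of interactions. Fix a nonempty set $A\subset\mathbb R^K\setminus C$ of signals, for instance a single point or $\{z:d(z)^2\ge r\}$. For $0<\beta<\gamma\le1$, we test
$$
H_0^\gamma:\ N<m^{1-\gamma}\qquad\text{against}\qquad H_1^\beta(A):\ \#\{j:z_j\in A\}\ge m^{1-\beta}.
$$
Nothing else is assumed about the $z_j$. The case $\gamma=1$ is the global null of no interaction. Smaller values of $\gamma$ will give confidence bounds for $N$.

The *risk* of a test is its size plus its largest type II error probability. Let $R_m$ be the infimum of the risk over all tests.

### 2.3 Existing Methodology

For $K=1$, $C=\{0\}$ and signals at $\sqrt r$ with $r<1$, the Ingster–Donoho–Jin boundary is
$$
\beta=\tfrac12+r\quad(r\le\tfrac14),\qquad \beta=1-(1-\sqrt r)^2\quad(r>\tfrac14).\tag{1}
$$
Cai and Wu (2014) and Kotekal (2021) obtained general formulas of this kind when the null distribution is given. Cai, Jin and Low (2007) studied confidence bounds for the number of nonzero means.

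For composite nulls, Zhao, Small and Su (2019), Heller and Solari (2024), Kim (2026), and Liu and Lin (2026) developed procedures that reduce conservativeness. Separation rates, up to constants or logarithmic factors, are known for positivity constraints (Juditsky and Nemirovski, 2002; Blanchard, Carpentier and Gutzeit, 2018), sparsity constraints (Carpentier and Verzelen, 2019) and norm balls (Kania et al., 2025). Rates do not locate a boundary such as (1), which concerns the constant multiplying $\sqrt{\log m}$.

Several tools below come from earlier work. Deconvolving a function that is small on the null region is the device of Jin (2008) and Carpentier and Verzelen (2019). Obtaining least favorable priors by duality follows Lepski, Nemirovski and Spokoiny (1999) and Polyanskiy and Wu (2019). Our envelope is a weighted extremal function in the sense of Siciak; see Klimek (1991). The recovery of psh functions and envelopes from Bergman kernels follows Demailly (1992) and Berman (2009).

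## 3 Proposed Methodology

### 3.1 The Detection Boundary

We first give the intuition, ignoring powers of $L$. Define
$$
g(x)=\tfrac12\left[1+\min\{\gamma,d(x)^2\}\right],\qquad w(a)=\max_{x\in\mathbb R^K}\{g(x)-|x-a|^2\}.\tag{2}
$$
Under the null, as many as $m^{2-2g(x)}$ observations can fall near $x$. A statistic $\sum_jf(Y_j)$ therefore has fluctuations of order at most $m$ when $|f|\le m^g$.

Its mean function $u(z)=\mathbb E_zf(Y)$ extends to an entire function with $|u(a+ib)|\le m^{w(a)+|b|^2}$. The null mean of the statistic is at most of order $m$ when $|u|\le1$ on $C$ and $|u|\le m^\gamma$ on $\mathbb R^K$. Signals at $z$ then stand out when $u(z)>m^\beta$. Since $L^{-1}\log|u|$ is psh, this suggests the following definition.

Call a psh function $v$ on $\mathbb C^K$ *feasible* if
$$
v(a+ib)\le w(a)+|b|^2\ \text{ on }\mathbb C^K,\qquad v\le0\ \text{ on }C,\qquad v\le\gamma\ \text{ on }\mathbb R^K,\tag{3}
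$$
and set
$$V_{C,\gamma}(z)=\sup\{v(z):v\text{ is feasible}\}.$$
For compact $A$, define
$$B_\gamma(A)=\inf_{z\in A}V_{C,\gamma}(z).$$

For general $A$ we must include limiting shapes of the null region. Say that closed sets $D_k$ converge to $D$ if their distance functions, truncated at $1$, converge locally uniformly. The empty set is allowed, at infinite distance from every point. By the Arzelà–Ascoli theorem, every sequence has a convergent subsequence. Let $\mathcal D(A)$ be the set of limits of $C-z_k$ with $z_k\in A$, and put
$$
B_\gamma(A)=\inf_{D\in\mathcal D(A)}V_{D,\gamma}(0).
$$
The two definitions agree for compact $A$.

**Theorem 1.** *Let $C\subset\mathbb R^K$ be nonempty and closed, let $A\subset\mathbb R^K\setminus C$ be nonempty, and let $0<\beta<\gamma\le1$.*

*(i) If $\beta<B_\gamma(A)$, then $R_m\to0$.*

*(ii) If $\beta>B_\gamma(A)$, then $R_m\to1$.*

For the global null we write $V=V_{C,1}$. The third condition in (3) is then redundant, since $w\le1$. Always $V\le w$, and the next result shows when the condition on $C$ makes a difference.

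**Proposition 1.** *Let $\gamma=1$ and $C\ne\mathbb R^K$.*

*(i) If $C$ is pluripolar, then $V=w\ge1/2$ almost everywhere on $\mathbb R^K$. If $C$ is the real zero set of a polynomial, equality holds at every $z\notin C$.*

*(ii) If $C$ is not pluripolar, then for every $\eta>0$ we have $V<\eta$ on some nonempty open subset of $\mathbb R^K\setminus C$.*

For $C=\{0\}$, part (i) and formula (2) give (1). The qualitative interaction nulls have interior points, so they fall under part (ii).

### 3.2 A Test That Attains the Boundary

Let $W(a+ib)$ be the smallest of those of the following numbers whose condition holds:
$$
w(a)+(1-L^{-1})|b|^2\ \ (\text{always}),\qquad \gamma\ \ (|b|\le L^{-1}),\qquad 0\ \ (|b|\le L^{-1}\text{ and }d(a)\le L^{-1}).
$$
Let $h_1,h_2,\dots$ be an orthonormal basis of the Hilbert space of entire functions with
$$\|h\|^2=\int_{\mathbb C^K}|h|^2m^{-W}<\infty.$$
Define
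$$
u(\zeta)=\sum_kh_k(\zeta)\overline{h_k(\bar\zeta)},\qquad f(x)=(L/\pi)^{K/2}\int_{\mathbb R^K}u(x+ib)\,m^{-|b|^2}db.\tag{4}
$$
At real points, $u(z)=\sup_{\|h\|\le1}|h(z)|^2$ is the diagonal of the Bergman kernel. We show in the Appendix that $\mathbb E_zf(Y)=u(z)\ge0$.

Put $F=f/\Lambda$ and $\Psi=F+F^2$, where $\Lambda\ge1$ is the smallest number for which
$$
|F|\le1,\qquad \sup_{z\in C}\mathbb E_z\Psi(Y)\le m^{-1},\qquad \sup_{z\in\mathbb R^K}\mathbb E_z\Psi(Y)\le m^{\gamma-1}.\tag{5}
$$
The *kernel test* rejects when
$$
S=\sum_{j=1}^m\Psi(Y_j)>2+\sqrt{8\Delta/\alpha}.
$$
Here $\alpha$ is the level and $\Delta$ allows for dependence, with $\Delta=1$ for independent features. The test uses neither $\beta$ nor $A$.

**Theorem 2.** *Suppose the errors are jointly normal with the stated marginals, and the correlation matrix of their $mK$ coordinates has largest eigenvalue at most $\Delta$. The kernel test has size at most $\alpha$ for every $m\ge8$. If $\Delta/\alpha=m^{o(1)}$, its power tends to one uniformly over $H_1^\beta(A)$, for every $A$ and $\beta$ with $\beta<B_\gamma(A)$.*

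### 3.3 Estimates That Are Only Asymptotically Normal

The mean of $f(Y)$ can be smaller than its standard deviation by a power of $m$. One might expect such cancellation to require a very accurate normal model. In fact, the following condition suffices.

**Condition A.** The errors are independent, and there is a known sequence $\tau=\tau_m\to0$ with $\tau\ge L^{-1}$ such that
$$
\mathbb E\,m^{2\zeta\cdot\varepsilon_j}=m^{\zeta^2+\rho_j(\zeta)}\qquad(\zeta\in\mathbb C^K,\ |\zeta|<1/\tau).
$$
Here $\rho_j$ is holomorphic, $\rho_j(0)=0$ and $|\rho_j|\le\tau$.

For example, suppose $\Sigma^{-1/2}(\hat\theta_j-\theta_j)$ is an average of $n$ independent centered vectors $\xi$ with identity covariance and $\mathbb Ee^{c_0|\xi|}\le2$ for a fixed $c_0>0$. For small complex $t$ we have $\log\mathbb Ee^{t\cdot\xi}=t^2/2+O(|t|^3)$, so
$$\rho_j(\zeta)=O\big(|\zeta|^3\sqrt{L/n}\big).$$
If $n/\log m\to\infty$, Condition A holds for large $m$ with $\tau=\max\{(L/n)^{1/9},L^{-1}\}$. The laws of the $\xi$ may be unknown, discrete, and different across features.

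The *smoothed test* adds independent $\mathcal N\{0,\tau I/(2L)\}$ noise to each $Y_j$. It then applies the kernel test, with $\Delta=1$, for the enlarged null region $C_\delta=\{x:d(x)\le\delta\}$, where $\delta=2\sqrt\tau$.

**Theorem 3.** *Under Condition A, the smoothed test has size at most $\alpha+O(m^{-2})$. For fixed $\alpha$ and $\beta<B_\gamma(A)$, its power tends to one uniformly over $H_1^\beta(A)$. Both statements are uniform over the error laws.*

Normal errors satisfy Condition A. Hence $B_\gamma(A)$ is also the minimax boundary over this larger class.

### 3.4 Quantifying the Number of Interactions by Inverting the Test

Return to independent normal errors. Run the kernel test at level $\alpha/\lceil L\rceil$ for each $\gamma=k/\lceil L\rceil$, $k=1,\dots,\lceil L\rceil$. Let $\hat N$ be the largest $m^{1-\gamma}$ for which it rejects, with $\hat N=0$ if it never rejects.

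**Proposition 2.** *We always have $\mathbb P(\hat N\le N)\ge1-\alpha$. If $0<\beta<B_1(A)$, there is a unique $\Gamma\in[\beta,1)$ with $B_\Gamma(A)=\beta$, and the following hold for every $\eta>0$.*

*(i) $\mathbb P(\hat N\ge m^{1-\Gamma-\eta})\to1$ uniformly over $H_1^\beta(A)$.*

*(ii) Every $1-\alpha$ lower confidence bound $\tilde N$ for $N$ satisfies*
$$\limsup_m\ \inf_{H_1^\beta(A)}\mathbb P(\tilde N\ge m^{1-\Gamma+\eta})\le\alpha.$$

## 4 Application to Qualitative Interactions

Throughout this section $\gamma=1$, and the errors are independent and normal.

### 4.1 When Supremum P-values Are Optimal

The likelihood ratio statistic for feature $j$ is $2LT_j^2$, where $T_j=d(Y_j)$. Its supremum p-value is a nonincreasing function of $T_j$. Call a global test *monotone* if it is a coordinatewise nondecreasing function of $(T_1,\dots,T_m)$. Examples are the Bonferroni, Simes and Fisher combinations of these p-values, and one-sided higher criticism over a fixed range of thresholds. Define
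$$
M(z)=\max_{x\in\mathbb R^K}\left[\min\{1,d(x)^2\}-|x-z|^2\right].\tag{6}
$$

**Theorem 4.** *Let $z\notin C$ and $A=\{z\}$.*

*(i) Suppose $C$ is a cone with nonempty interior. The smallest risk of a monotone test tends to $0$ if $\beta<M(z)$ and to $1$ if $\beta>M(z)$.*

*(ii) For every closed $C$, we have $M(z)\le V(z)\le w(z)$. Moreover, $V(z)=M(z)$ if and only if $w(z)=M(z)$.*

Optimality can therefore be decided by comparing the two elementary formulas (2) and (6).

### 4.2 Explicit Results for Two Sub-populations

Let $K=2$ and let $\Sigma$ be a multiple of the identity. The complement of each null region in Section 2.1 consists of wedges with a common half-angle $\omega$. Put $\lambda=1/\sin^2\omega$ and place the signal on the axis of a wedge:

| Null region | Signal $z$ | $\lambda$ |
|---|---|---|
| Positive/negative | $(s,-s)/\sqrt2$ | $2$ |
| Relative difference | $(s,0)$ | $1+\kappa^2$ |
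| Omnibus | $(s,-s)/\sqrt2$ | $2(1+\kappa^2)/(1+\kappa)^2$ |

The second row is an exact absence/presence interaction. Let $r=d(z)^2=s^2/\lambda$, and suppose $0<r<1$.

**Proposition 3.** *In each of the three cases,*
$$
M(z)=\begin{cases}\lambda r/(\lambda-1),&\sqrt r\le1-1/\lambda,\\ 1-\lambda(1-\sqrt r)^2,&\text{otherwise.}\end{cases}
$$

*(i) $V(z)=M(z)$ if $M(z)\ge1-1/(4\lambda)$, and $V(z)>M(z)$ otherwise.*

*(ii) If $q=\lambda\sqrt r/(\lambda-1)$ satisfies $q^2\le1/2$, then*
$$
\sqrt{(2-4q^2)M(z)}\ \le\ V(z)\ \le\ k_0\sqrt{(2+4r)M(z)}.
$$
*Here $k_0=\kappa/\sqrt{\kappa^2-1}$ for the relative difference null, and $k_0=1$ for the other two.*

By part (i), monotone tests reach the boundary exactly when $\beta\ge1-1/(4\lambda)$. This means $\beta\ge7/8$ for the Gail–Simon null, and
$$\beta\ge1-\frac1{4(1+\kappa^2)}$$
for the relative difference null. The latter range disappears in the absence/presence limit $\kappa\to\infty$.

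Part (ii) measures the loss. For small $r$, the value $M(z)$ is proportional to the sample size $n$. As $\beta\downarrow0$, monotone tests need $M(z)\ge\beta$, whereas $M(z)=\{1+o(1)\}\beta^2/2$ suffices for the kernel test. Monotone tests thus need at least $\{2-o(1)\}/\beta$ times as many subjects.

For example, take the relative difference null with $\kappa=2$ and $\beta=0.3$. The kernel test succeeds at $M(z)=0.052$, so the asymptotic saving exceeds a factor of five.

## 5 Discussion

The detection boundary for a composite null hypothesis is the value of the extremal problem (3). Whether that value reduces to a real-variable formula depends on whether the null region is pluripolar. For qualitative interactions, supremum p-values lose information except when the interactions are extremely rare.

The results concern detection and counting, and do not identify which features interact. They leave open the critical case $\beta=B_\gamma(A)$, and in general the boundary is given variationally rather than in closed form. Dependence and non-normality are treated separately, with $\Sigma$ known. The power statements ignore logarithmic factors, and we have not evaluated the kernel test numerically. Its advantage at a given finite $m$ remains to be measured.

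## Appendix

The letter $c$ denotes positive constants depending only on $K$, which may change from line to line. Since $L>2$, powers of $L$ absorb such constants. The normal density gives
$$
\mathbb P(|\varepsilon|^2\ge t)\le L^cm^{-t}\ \ (t\le4),\qquad \mathbb P(|\varepsilon-x|\le L^{-1})\ge L^{-c}m^{-|x|^2}\ \ (|x|\le2).\tag{7}
$$

### Theoretical Results for the Kernel Test

**Lemma 1.** *The functions $g$ and $w$ are $1$-Lipschitz, and $1/2\le g\le w\le(1+\gamma)/2$. The function $w(a)+|a|^2$ is convex. Moreover,*
$$w(a)\le\tfrac12+d(a)^2,\qquad g(x)=\min_a\{w(a)+|x-a|^2\}.$$

**Proof of Lemma 1.** The Lipschitz property and the first bounds follow from (2). The function $w(a)+|a|^2$ is a supremum of affine functions.

With $t=|x-a|$,
$$g(x)-t^2\le\tfrac12+\tfrac12\{d(a)+t\}^2-t^2\le\tfrac12+d(a)^2.$$

Finally, $g(x)\le w(a)+|x-a|^2$ for every $a$. If $d(x)^2\ge\gamma$, equality holds at $a=x$. Otherwise let $a$ be the midpoint between $x$ and a nearest point of $C$. Then $w(a)+|x-a|^2\le\frac12+\frac14d(x)^2+\frac14d(x)^2=g(x)$. ∎

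**Lemma 2.** *The function $f$ in (4) is real, $\mathbb E_zf(Y)=u(z)$ for all real $z$, and $\Lambda\le L^cm$.*

**Proof of Lemma 2.** Let
$$\mathcal K(\zeta)=\sum_k|h_k(\zeta)|^2=\sup_{\|h\|\le1}|h(\zeta)|^2.$$
By the sub-mean value inequality, $\mathcal K(\zeta)$ is at most $ct^{-2K}$ times the supremum of $m^W$ on the ball of radius $t$ about $\zeta$. Thus $\mathcal K$ is locally bounded and $u$ is entire. Taking $t=L^{-1}$ gives
$$
0\le u\le L^c\ \text{ on }C,\qquad 0\le u\le L^cm^\gamma\ \text{ on }\mathbb R^K.\tag{8}
$$

Next take $t=\{L(1+|b|)\}^{-1}$. On this ball $W\le w(a)+(1-L^{-1})|b|^2+4/L$. Since $|u(\zeta)|^2\le\mathcal K(\zeta)\mathcal K(\bar\zeta)$,
$$
|u(a+ib)|\le L^c(1+|b|)^{2K}e^{-|b|^2}m^{w(a)+|b|^2}.\tag{9}
$$
The integral defining $f$ therefore converges. It is real because $u(\bar\zeta)=\overline{u(\zeta)}$.

The decay in (9) permits a contour shift, one coordinate at a time. For every real $a$,
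$$
f(x)=(L/\pi)^{K/2}\int u(a+ib)\,m^{(a+ib-x)^2}db.\tag{10}
$$
Hence $|f(x)|\le L^cm^{w(a)+|a-x|^2}$. Minimizing over $a$ and using Lemma 1 gives $|f|\le L^cm^g$.

Putting $a=z$ in (10), we obtain
$$
f(x)\phi_z(x)=(L/\pi)^K\int u(z+ib)\,m^{-|b|^2}e^{2iLb\cdot(z-x)}db.
$$
The left side is integrable in $x$, so Fourier inversion gives $\int f\phi_z=u(z)$.

We have $|f|\le L^cm$ and $f^2\le L^cm^{1+\gamma}$ everywhere. For $z\in C$,
$$\mathbb E_zf(Y)^2\le L^cm\,\mathbb E\,m^{\min(1,|\varepsilon|^2)}\le L^cm,$$
by direct integration over $|\varepsilon|\le1$ and by (7) outside that ball. Together with (8), these bounds show that (5) holds with $\Lambda=L^cm$ for a large enough $c$. ∎

We use the following result (Hörmander, 1990, Theorem 4.4.2). Let $\Phi$ be psh on $\mathbb C^K$, and let $\vartheta$ be a $\bar\partial$-closed $(0,1)$-form with $\int|\vartheta|^2e^{-\Phi}<\infty$. Then $\bar\partial\xi=\vartheta$ has a solution with
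$$
\int|\xi|^2e^{-\Phi}(1+|\zeta|^2)^{-2}\le\int|\vartheta|^2e^{-\Phi}.\tag{11}
$$

**Lemma 3.** *Let $0\le\delta_m\to0$ and $\gamma\le\gamma_m\le1$. Construct $u_m$ from $C_{\delta_m}$ and $\gamma_m$. Then*
$$
\liminf_m\ \inf\{L^{-1}\log u_m(z):\operatorname{dist}(z,A)\le\delta_m\}\ \ge\ B_\gamma(A).
$$

**Proof of Lemma 3.** Increasing $\gamma_m$ increases the weight exponent $W$, and hence increases $u_m$ on $\mathbb R^K$. So assume $\gamma_m=\gamma$.

Take any $z_m$ within $\delta_m$ of $A$. Every subsequence has a further subsequence along which $D_m=C_{\delta_m}-z_m$ converges to some $D\in\mathcal D(A)$. The construction commutes with translations. We may therefore let $w_m,W_m,u_m$ refer to $D_m$, and let $w$ refer to $D$. Then $w_m\to w$ locally uniformly. It suffices to show that
$$\liminf L^{-1}\log u_m(0)\ge v(0)$$
for every $v$ feasible for $D$. Replacing $v$ by $\max(v,0)$, assume $v\ge0$.

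*Step 1: a smooth minorant of the weight.* Fix $0<\eta<1/8$, and let $E=\{a\in\mathbb R^K:|a|^2\le1/\eta\}$. Let $v_t$ be the convolution of $v$ with a radial mollifier of radius $t$. These functions are smooth and psh, and they decrease to $v$ as $t\downarrow0$. By compactness and Lemma 1, we can fix $t$ so small that
$$
v_t<\eta\ \text{ on }D\cap E,\qquad v_t<\gamma+\eta\ \text{ on }E,\qquad v_t(a+ib)\le w(a)+|b|^2+\eta\ \text{ on }\mathbb C^K.
$$
By continuity and $D_m\to D$, the following hold for large $m$ and all $a\in E$:

- $v_t(a+ib)\le w_m(a)+|b|^2+2\eta$ for all $b$;
- $v_t(a+ib)\le\gamma+2\eta$ if $|b|\le L^{-1}$;
- $v_t(a+ib)\le2\eta$ if $|b|\le L^{-1}$ and $\operatorname{dist}(a,D_m)\le L^{-1}$.

The function $\psi=(1-4\eta)v_t-2\eta\operatorname{Re}\zeta^2-3\eta$ is smooth and psh. We claim that for large $m$,
$$
\psi+\eta|\zeta|^2=(1-4\eta)v_t-\eta|a|^2+3\eta|b|^2-3\eta\ \le\ W_m.\tag{12}
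$$
For $a\in E$, this follows from the three bounds above. For $a\notin E$, the bounds $w\le1$ and $\eta|a|^2>1$ make the left side at most $(1-\eta)|b|^2-3\eta$. This is at most $W_m$ once $L^{-1}\le\eta$.

*Step 2: an entire function of small norm.* Choose a smooth $\chi$ equal to $1$ near $0$ and supported in a ball on which $|\psi-\psi(0)|\le\eta$. Apply (11) with
$$\vartheta=\bar\partial\chi,\qquad \Phi=L\psi+2K\log|\zeta|.$$
The right side of (11) is $O(m^{\eta-\psi(0)})$.

The solution $\xi$ is holomorphic near $0$. It vanishes at $0$, because $|\zeta|^{-2K}$ is not integrable there. Thus $h=\chi-\xi$ is entire and $h(0)=1$.

By (12),
$$m^{-W_m}\le m^{-\psi}e^{-\eta|\zeta|^2}\le c_\eta e^{-\Phi}(1+|\zeta|^2)^{-2},$$
with $c_\eta$ independent of $m$. It follows that $\|h\|^2=O(m^{\eta-\psi(0)})$. Since $u_m(0)\ge\|h\|^{-2}$,
$$\liminf L^{-1}\log u_m(0)\ge\psi(0)-\eta\ge(1-4\eta)v(0)-4\eta.$$
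Let $\eta\downarrow0$. ∎

**Proof of Theorem 2.** Let $\mu=\mathbb ES$. Since $|F|\le1$ and $\mathbb E_zF\ge0$, we have
$$\mathbb E_z\Psi^2\le4\mathbb E_zF^2\le4\mathbb E_z\Psi\quad\text{for every }z.$$
This gives $\operatorname{Var}S\le4\mu$ under independence.

Under dependence, the standard Hermite argument gives $\operatorname{Var}S\le4\Delta\mu$, as follows. Let $R=[R_{ij}]$ be the correlation matrix, in $K\times K$ blocks. With normalized Hermite coefficient tensors $t_{jk}$,
$$\operatorname{Cov}\{\Psi(Y_i),\Psi(Y_j)\}=\sum_{k\ge1}\langle t_{ik},R_{ij}^{\otimes k}t_{jk}\rangle.$$
Because $R_{jj}=I$, the block matrix $\Delta I-[R_{ij}^{\otimes k}]$ is a principal submatrix of $(\Delta I-R)\otimes R^{\otimes(k-1)}$. It is therefore positive semidefinite. Hence $\operatorname{Var}S\le\Delta\sum_j\operatorname{Var}\Psi(Y_j)\le4\Delta\mu$.

Under $H_0^\gamma$, condition (5) gives $\mu\le1+Nm^{\gamma-1}\le2$. Chebyshev's inequality bounds the size by $\alpha$.

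Under $H_1^\beta(A)$, every summand has nonnegative mean. Lemmas 2 and 3 give, uniformly,
$$\mu\ge m^{1-\beta}\inf_Au/\Lambda\ge m^{B_\gamma(A)-\beta-o(1)}.$$
For large $m$ this exceeds twice the critical value. The type II error probability is then at most $16\Delta/\mu\to0$. ∎

### Theoretical Results for the Detection Boundary

**Proof of Theorem 1.** Part (i) follows from Theorem 2 with $\alpha=1/L$.

For part (ii), choose $D\in\mathcal D(A)$ with $V_{D,\gamma}(0)<\beta$. The set $D$ is nonempty, since the constant $\gamma>\beta$ is feasible for the empty set. In this proof $d,g,w$ refer to $D$. For a finite signed measure $\nu$, write $\phi_\nu=\int\phi_z\,\nu(dz)$.

*Step 1: a background distribution.* Let $Q$ be the probability measure on the lattice $L^{-1}\mathbb Z^K$ with masses proportional to $e^{-|\xi|}$. Let $Q_D$ be its image under a choice of nearest points in $D$. Put
$$G_*=\tfrac12Q_D+L^{-1}m^{-\gamma}Q,\qquad p=\phi_{G_*}.$$
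Every $x$ is within $\sqrt K/L$ of a lattice point of mass at least $L^{-c}e^{-|x|}$. The image of that point in $D$ is within $d(x)+2\sqrt K/L$ of $x$. Using the first part of $G_*$ when $d(x)^2\le\gamma$, and the second otherwise, gives
$$
p(x)\ge L^{-c}e^{-|x|}m^{1-2g(x)}.\tag{13}
$$
In particular, every $\phi_z$ belongs to the real Hilbert space with norm $\|k\|_*^2=\int k^2/p$.

*Step 2: duality.* Let $\mathcal S$ consist of the functions $\phi_\nu+k$, where $\nu$ is a finitely supported signed measure and
$$|\nu|(D)+m^\gamma|\nu|(D^c)\le1,\qquad \|k\|_*\le m^{-1/2}.$$
This set is convex and symmetric, and it contains a neighborhood of zero. We claim that $L^2m^{-\beta}\phi_0\in\mathcal S$ for all large $m$.

If this fails for some $m$, the separation theorem gives a continuous linear functional $\ell$ with
$$\sup_{\mathcal S}\ell=1\le L^2m^{-\beta}\ell(\phi_0).$$
Write $\ell(k)=\int f_0k$. Then $\int f_0^2p\le m$. Define $U(\zeta)=\int f_0\phi_\zeta$, where $\phi_\zeta(x)=(L/\pi)^{K/2}m^{-(x-\zeta)^2}$. The definition of $\mathcal S$ yields
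$$|U|\le1\ \text{ on }D,\qquad |U|\le m^\gamma\ \text{ on }\mathbb R^K,\qquad U(0)\ge m^\beta/L^2.$$

By the Cauchy–Schwarz inequality and (13),
$$
|U(a+ib)|^2\le L^cm^{2|b|^2}\int e^{|x|}m^{2g(x)-2|x-a|^2}dx.
$$
The exponent $2\{g(x)-|x-a|^2-w(a)\}$ is nonpositive and is at most $1-2|x-a|^2$. As $L\ge1$, the integrand is at most $m^{2w(a)}e^{|x|+1-2|x-a|^2}$. Thus $U$ is entire, and
$$|U(a+ib)|\le L^ce^{|a|^2}m^{w(a)+|b|^2}.$$
With this value of $c$, the psh function
$$v(\zeta)=(L+1)^{-1}\log\left|L^{-c}e^{-\zeta^2}U(\zeta)\right|$$
satisfies all three conditions in (3) for $D$. However,
$$v(0)\ge\frac{\beta L-(c+2)\log L}{L+1},$$
which exceeds $V_{D,\gamma}(0)$ for large $m$. This proves the claim.

*Step 3: two priors.* Write $L^2m^{-\beta}\phi_0=\phi_\nu+k$ as in Step 2, and let $s=2/L^2$. With $\delta_0$ the unit mass at $0$, define
$$
G_0=G_*+s\nu^++t_0Q_D,\qquad G_1=G_*+2m^{-\beta}\delta_0+s\nu^-+t_1Q_D,
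$$
where $t_0,t_1$ make the total masses equal to one. They are nonnegative for large $m$. Both mixtures integrate to one, so
$$\phi_{G_1}-\phi_{G_0}=s\Big\{k-\Big(\int k\Big)\phi_{Q_D}\Big\}.$$
We have $|\int k|\le\|k\|_*$, $\|\phi_{Q_D}\|_*^2\le2$ and $\phi_{G_0}\ge p$. Hence
$$\chi^2(\phi_{G_1}\,\|\,\phi_{G_0})\le6s^2/m.$$
The chi-square divergence between the $m$-fold products is at most $e^{6s^2}-1\to0$. Their total variation distance therefore tends to zero.

*Step 4: return to $C$.* The measure $G_0$ is discrete, and $D$ is a limit of sets $C-z$ with $z\in A$. By dominated convergence, for each $m$ we can choose $z\in A$ so that moving each atom of $G_0$ in $D$ to a nearest point of $C-z$ changes $\phi_{G_0}$ by at most $m^{-2}$ in total variation. Make this change, and translate both priors by $z$.

Draw the effects independently from either prior. Under the first, $\mathbb EN\le(L^{-1}+s)m^{1-\gamma}$, so $H_0^\gamma$ holds with probability tending to one. The second gives mass at least $2m^{-\beta}$ to $z$, so $H_1^\beta(A)$ holds with probability tending to one. The total variation distance between the two laws of the data tends to zero. Hence $R_m\to1$. ∎

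**Proof of Proposition 1.** We use three standard facts (Klimek, 1991):

- A pluripolar set lies in $\{\psi=-\infty\}$ for some psh $\psi\le\log(1+|\zeta|)$.
- A pluripolar set meets $\mathbb R^K$ in a set of Lebesgue measure zero.
- The supremum of a family of psh functions that is locally bounded above equals its upper semicontinuous regularization outside a pluripolar set (Bedford and Taylor, 1982).

(i) The function $w(a)+|b|^2=\{w(a)+|a|^2\}-\operatorname{Re}\zeta^2$ is psh by Lemma 1. Choose $\psi$ as above for $C$. Since $\psi-1\le|\zeta|^2$, the function
$$(1-2\eta)\{w(a)+|b|^2\}+\eta(\psi-1-\operatorname{Re}\zeta^2)$$
is feasible for $0<\eta<1/2$. Letting $\eta\downarrow0$ gives $V(z)=w(z)$ wherever $\psi(z)>-\infty$. If $C$ is the real zero set of a polynomial $P$, take $\psi=(\deg P)^{-1}\log|P|$ minus a constant.

(ii) We have $V=0$ on $C$. By the third fact, $V$ tends to zero at some point of $C$. This suffices if $C$ has empty interior.

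Otherwise take an interior point $x$, and let $t_0$ be the radius of the largest closed ball about $x$ contained in $C$. For a feasible $v$ and a real unit vector $e$, the function $t\mapsto v(x+te)$ is at most $1+(\operatorname{Im}t)^2$ and is nonpositive on $[-t_0,t_0]$. Apply the maximum principle in the disk $|t|<2t_0$ with this segment removed. The endpoint $t_0$ is a regular boundary point, so $V(x+te)\to0$ as $t\downarrow t_0$, uniformly in $e$. The open set $\mathbb R^K\setminus C$ comes arbitrarily close to the ball, which completes the proof. ∎

**Proof of Proposition 2.** If $\hat N>N$, one of the $\lceil L\rceil$ tests has rejected a true null hypothesis. This proves the coverage statement.

The function $g(x)-|x-a|^2$ is the infimum of
$$\tfrac12(1+\gamma)-|x-a|^2\qquad\text{and}\qquad\tfrac12(1+|x-y|^2)-|x-a|^2,\quad y\in C.$$
It is therefore jointly concave in $(x,\gamma)$. So $w(a)$ is concave and nondecreasing in $\gamma$, and the same holds for each $D\in\mathcal D(A)$.

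Convex combinations of feasible functions now show that $V_{D,\gamma}(0)$ is concave and nondecreasing in $\gamma$. Hence so is $B_\gamma(A)$, which is thus continuous on $(0,1]$. Since $B_\beta(A)\le\beta<B_1(A)$, the solution $\Gamma$ exists and is unique.

For (i), fix $\gamma\in(\Gamma,1]$ with $\gamma<\Gamma+\eta$, and let $\gamma_m$ be the smallest grid value that is at least $\gamma$. By Lemma 3 and the proof of Theorem 2, the test at $\gamma_m$ rejects with probability tending to one. On that event $\hat N\ge m^{1-\gamma}/e$.

For (ii), first suppose $\Gamma>\beta$. Choose $\gamma$ with $\max(\beta,\Gamma-\eta)<\gamma<\Gamma$. Rejecting when $\tilde N\ge m^{1-\gamma}$ is a level $\alpha$ test of $H_0^\gamma$, and Theorem 1(ii) applies. If $\Gamma=\beta$, apply the coverage property with $\lceil m^{1-\beta}\rceil$ effects in $A$ and the rest in $C$. ∎

### Theoretical Results for Asymptotically Normal Estimates

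The next lemma shows that a smoothed estimate is almost exactly normal about a slightly perturbed mean. Its proof uses the saddlepoint method (Daniels, 1954).

**Lemma 4.** *Let $\varepsilon$ satisfy Condition A, and let $X$ be $\varepsilon$ plus independent $\mathcal N\{0,\tau I/(2L)\}$ noise. There is a probability measure $\nu$ on $\{|x|\le2\sqrt\tau\}$ such that the law of $X$ is within $O(m^{-3})$ of $\phi_\nu$ in total variation. The bound is uniform over the error laws.*

**Proof of Lemma 4.** Take $m$ large throughout. Let $\Omega=[-4/\sqrt\tau,4/\sqrt\tau]^K$, and define
$$
\Xi_x(\zeta)=\tau\zeta^2+\rho(\zeta)-2\zeta\cdot x,\qquad k(x)=(L/\pi)^K\int_\Omega m^{\Xi_x(ib)}db.
$$
The function $k$ is real, since $\rho$ is real on real points. Let $p$ be the density of $X$. The convolution $\phi_0*k$ is the Fourier inversion integral for $p$, restricted to the frequencies $2Lb$ with $b\in\Omega$. The characteristic function of $X$ at $2Lb$ has modulus at most $m^{-\tau|b|^2}$. Therefore
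$$\|p-\phi_0*k\|_\infty\le L^cm^{-16}.$$

For $|a|\le3/\sqrt\tau$ and $b\in\Omega$, we have $|a+ib|\le1/(2\tau)$. On this region, Cauchy's estimates bound the first derivatives of $\rho$ by $c\tau^2$ and the second derivatives by $c\tau^3$. If also $a\cdot x\ge-1$, we claim that
$$
\Big|k(x)-(L/\pi)^K\int_\Omega m^{\Xi_x(a+ib)}db\Big|\le m^{-4}.\tag{14}
$$
To see this, differentiate $\int_\Omega m^{\Xi_x(ta+ib)}db$ in $t\in[0,1]$. By the Cauchy–Riemann equations and the divergence theorem, the derivative has modulus at most $|a|\int_{\partial\Omega}m^{\operatorname{Re}\Xi_x}$. On $\partial\Omega$ we have $\operatorname{Re}\Xi_x\le9-16+\tau+2$. All other factors are at most $L^c$, which proves (14).

If $|x|>2\sqrt\tau$, take $a=2x/(|x|\sqrt\tau)$. Then $\operatorname{Re}\Xi_x(a+ib)\le-4+\tau$, so $|k(x)|\le m^{-3}$.

If $|x|\le2\sqrt\tau$, let $a$ minimize $\Xi_x$ over the real ball $|a|\le3/\sqrt\tau$. The outward derivative on the boundary is at least $2\sqrt\tau-c\tau^2>0$, so $\nabla\Xi_x(a)=0$. This gives $x=\tau a+\nabla\rho(a)/2$, and hence $a\cdot x\ge-1$. Taylor's formula gives
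$$\Xi_x(a+ib)=\Xi_x(a)-\tau|b|^2\{1+O(\tau^2)\},$$
with a complex error term. After the substitution $y=\sqrt{L\tau}\,b$, the integral in (14) is a positive multiple of
$$\int_{[-4\sqrt L,\,4\sqrt L]^K}e^{-|y|^2\{1+O(\tau^2)\}}dy.$$
This tends to $\pi^{K/2}$, uniformly in $x$. So its real part is positive, and $k(x)\ge-m^{-3}$.

Let $k_+(x)=\max\{k(x),0\}\,\mathbf 1\{|x|\le2\sqrt\tau\}$. We have shown that
$$\|p-\phi_0*k_+\|_\infty\le2m^{-3}.$$
Chernoff's bound, with $\zeta$ equal to $\pm2$ times a coordinate vector, shows that $p$ has mass $O(m^{-3})$ outside $[-2,2]^K$. The fraction of the mass of $\phi_0*k_+$ outside that cube is also $O(m^{-3})$. Thus $\int k_+=1+O(m^{-3})$, and normalizing $k_+$ gives $\nu$. ∎

**Proof of Theorem 3.** By Lemma 4 and independence, the law of the smoothed data is within $O(m^{-2})$ in total variation of a mixture of normal models. In each of these models the means $z_j'$ satisfy $|z_j'-z_j|\le\delta$.

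Condition on the $z_j'$. At most $N$ of them lie outside $C_\delta$, so Theorem 2 gives the size bound. Under the alternative, at least $m^{1-\beta}$ of them lie within $\delta$ of $A$. Lemma 3 covers such points, so the power calculation in the proof of Theorem 2 applies unchanged. ∎

### Theoretical Results for Supremum P-values

**Proof of Theorem 4.** Let $x_0$ attain the maximum in (6). Put $q=\min\{1,d(x_0)\}$ and $M=M(z)$. Then $M=q^2-|x_0-z|^2>0$.

(i) Suppose $\beta<M$, and count the $j$ with $T_j\ge q-L^{-1}$. By (7), the count has mean at most $L^cm^{1-q^2}$ under the null and at least $L^{-c}m^{1-q^2+M-\beta}$ under the alternative. Reject when it exceeds $m^{1-q^2+(M-\beta)/2}$. This test is monotone, and its risk tends to zero by the Markov and Chebyshev inequalities.

Now suppose $\beta>M$. Since $C$ is a proper cone, some point lies at distance $3$ from it. This gives $y_0\in C$ and a unit vector $e$ with $d(y_0+te)=t$ for $0\le t\le3$. Under the null, put every effect at $y_0$. By (7),
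$$\mathbb P(T_j\ge t)\ge L^{-c}m^{-t^2}\qquad(0<t\le1).$$

The cone also contains a ball of radius $2$, with center $y_1$ say. Draw each effect independently, equal to $z$ with probability $2m^{-\beta}$ and to $y_1$ otherwise. The alternative then holds with probability tending to one. If $d(x)\ge t$ and $t\le1$, then $|x-z|^2\ge t^2-M$ by (6). So under this mixture,
$$\mathbb P(T_j\ge t)\le L^c(m^{M-\beta-t^2}+m^{-4})\qquad(0<t\le1).$$
For large $m$, this is below the null tail probability on all of $(0,1]$. It is $o(1/m)$ at $t=1$. Under the quantile coupling, with probability tending to one every alternative statistic is at most its null counterpart. The average power of a monotone test is therefore at most its size plus $o(1)$.

(ii) The bound $V\le w$ is part of (3). The function
$$v_0(\zeta)=q^2-\operatorname{Re}(\zeta-x_0)^2=q^2-|a-x_0|^2+|b|^2$$
is feasible, because $q\le d(x_0)$ and $q^2\le g(x_0)$. Hence $V(z)\ge v_0(z)=M$. It remains to prove that $V(z)>M$ when $w(z)>M$.

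The slack of $v_0$ in the first condition of (3) is
$$\sigma(a)=w(a)-q^2+|a-x_0|^2.$$
It is nonnegative and convex, it is at least $|a-x_0|^2-\frac12$, and $\sigma(z)>0$. The set $E=\{\sigma\le\sigma(z)/2\}$ is compact and convex, and it excludes $z$. Choose a ball, with center $x_1$ and radius $r_1$, that contains $E$ in its interior and whose closure excludes $z$. For $0<t\le1$, consider the psh function
$$\xi(\zeta)=\operatorname{Re}(\zeta-x_1)^2-r_1^2+t\log|(\zeta-x_0)^2-q^2|.$$
The logarithm is at most $|a-x_0|^2+|b|^2$, so
$$\xi(a+ib)\le|a-x_1|^2-r_1^2+t|a-x_0|^2.$$
Fix $t$ so small that this bound is nonpositive on $E$ and that
$$\xi(z)=|z-x_1|^2-r_1^2+t\log M>0.$$

Outside $E$, the function $\sigma$ is bounded away from zero and grows quadratically. Hence $\xi(a+ib)\le c_1\sigma(a)$ everywhere, for some constant $c_1$.

For $a\in C$, put $y=-v_0(a)=|a-x_0|^2-q^2\ge0$. Then $\xi(a)\le c_2(1+y)+t\log y\le c_3y$ for some constants $c_2,c_3$.

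Thus $v_0+\eta\xi$ is feasible for small $\eta>0$, and its value at $z$ exceeds $M$. ∎

**Proof of Proposition 3.** We have $d(x)\le|x|/\sqrt\lambda$, with equality on the axis through $z$. Hence $|x-z|\ge\sqrt\lambda\,\{d(x)-\sqrt r\}$, with equality on that axis beyond $z$. It follows that
$$
M(z)=\max_{\sqrt r\le t\le1}\{t^2-\lambda(t-\sqrt r)^2\},\qquad w(z)=\max_{\sqrt r\le t\le1}\{\tfrac12(1+t^2)-\lambda(t-\sqrt r)^2\}.
$$
The unique maximizers are $\min\{1,\lambda\sqrt r/(\lambda-1)\}$ and $\min\{1,2\lambda\sqrt r/(2\lambda-1)\}$, respectively. This gives the formula for $M=M(z)$.

The second objective exceeds the first except at $t=1$. So $w(z)=M$ exactly when both maximizers equal $1$. That is the condition $\sqrt r\ge1-1/(2\lambda)$, or equivalently $M\ge1-1/(4\lambda)$. Part (i) now follows from Theorem 4.

For part (ii), define $J(t)=|\operatorname{Im}\sqrt t|$ on $\mathbb C$. This function is continuous and nonnegative, vanishes on $[0,\infty)$, and is harmonic elsewhere. It is therefore subharmonic. Its square, $(|t|-\operatorname{Re}t)/2$, is subadditive, and does not decrease when a positive number is subtracted from $t$.

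*Lower bound.* Let $x_0$ be the maximizer in (6), so that $d(x_0)=q$. Put
$$v(\zeta)=\sqrt{2-4q^2}\;J\big((\zeta-x_0)^2-q^2\big).$$
This psh function vanishes on $C$. By subadditivity and the inequality of arithmetic and geometric means,
$$v(a+ib)\le2\sqrt{(\tfrac12-q^2)(|b|^2+q^2)}\le\tfrac12+|b|^2.$$
So $v$ is feasible, and $v(z)=\sqrt{(2-4q^2)M}$.

*Upper bound.* Suppose $\tilde v$ is upper semicontinuous on $\mathbb C$, and is subharmonic except at finitely many nonzero points. Suppose also that $\tilde v(t)\le P+Q(\operatorname{Im}t)^2$ with $P,Q>0$, and that $\tilde v(t)\le0$ for real $t$ with $|t|\ge t_0$. Then
$$\tilde v(0)\le2t_0\sqrt{PQ}.\tag{15}$$
Indeed, remove the two real rays $|t|\ge t_0$ from the strip $|\operatorname{Im}t|<\sqrt{P/Q}$. The function $2\sqrt{PQ}\,J(t^2-t_0^2)$ is harmonic on the remaining domain. It is at least $2\sqrt{PQ}\,|\operatorname{Im}t|$, so it dominates $\tilde v$ on the boundary. The maximum principle for subharmonic functions that are bounded above allows finitely many exceptional points, including infinity. This proves (15).

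Now let $v$ be feasible. By Lemma 1, $v(a+ib)\le\frac12+d(a)^2+|b|^2$.

For the positive/negative and omnibus nulls, rotate so that $z=(s,0)$ and $C=\{|x_2|\ge|x_1|\tan\omega\}$. Then $\tilde v(t)=v(s,t)$ satisfies the hypotheses of (15) with
$$P=\tfrac12+r,\qquad Q=1,\qquad t_0^2=s^2\tan^2\omega=M.$$

For the relative difference null, take
$$\tilde v(t)=\max_\pm v\Big(\pm\sqrt{s^2+t^2/\kappa^2},\ t\Big).$$
This is upper semicontinuous, and it is subharmonic away from the two branch points. Write $a+ib$ for either argument of $v$. The properties of $J$ give
$$|b_1|\le|b_2|/\kappa,\qquad |a_2|/\kappa\le|a_1|\le s+|a_2|/\kappa.$$
Hence $d(a)=\max\{0,|a_1|-\kappa|a_2|\}/\sqrt{1+\kappa^2}\le\sqrt r$. For real $t$, both arguments lie in $C$ once $t^2\ge s^2/(\kappa^2-\kappa^{-2})$. So (15) applies with
$$P=\tfrac12+r,\qquad Q=1+\kappa^{-2},\qquad Qt_0^2=\frac{s^2}{\kappa^2-1}=k_0^2M.$$

In each case $v(z)\le\tilde v(0)\le k_0\sqrt{(2+4r)M}$. Taking the supremum over $v$ completes the proof. ∎
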